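\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\title[Bounded torsion in elliptic spaces]{Bounded torsion in elliptic spaces and finiteness of stable homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{elliptic space, loop space homology, torsion, nonnegative curvature}
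\subjclass[2020]{55P35, 55P62, 53C20}

\begin{document}

\begin{abstract}
A simply connected finite complex is elliptic if its loop space homology grows polynomially over every field. We show that the torsion in the integral homology of an elliptic complex with nonzero Euler characteristic is bounded in terms of the dimension. In each dimension such complexes therefore have finitely many homotopy types after one suspension, although they can have infinitely many rational homotopy types. With no assumption on the Euler characteristic, we show that each even homotopy group takes finitely many values. The proofs attach to a sequence of elliptic complexes an elliptic Sullivan algebra in characteristic zero which records their torsion of growing order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and boundedness of torsion in elliptic spaces}

Let $X$ be a simply connected finite CW complex and let $p$ be a prime. Following F\'elix, Halperin and Thomas \cite{FHT2}, we call $X$ \emph{$p$-elliptic} if $\sum_{k\le N}\dim H_k(\Omega X;\F_p)$ is bounded by a polynomial in $N$, and \emph{elliptic} if it is $p$-elliptic for every $p$. Simply connected compact homogeneous spaces and biquotients are elliptic. Bott's conjecture, in its integral form, asserts that every simply connected closed manifold of nonnegative sectional curvature is elliptic.

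The rational theory is well understood. By work of Halperin \cite{Ha} and Friedlander--Halperin \cite{FH}, the ranks of the homology and homotopy groups of an elliptic complex are bounded in terms of its dimension. Whether ellipticity also bounds torsion has remained open. The question matters in geometry. Gromov \cite{G2} bounded the number of generators of the homology of a nonnegatively curved manifold, but their orders are unbounded already for positively curved $7$-manifolds \cite{AW}. In each even dimension, on the other hand, only finitely many positively curved manifolds are expected to exist \cite{Z}. For nonnegative curvature this is false: answering a question of Grove, Totaro \cite{To} found infinitely many rational homotopy types among $6$-dimensional biquotients, all of Euler characteristic $8$. He asked what weaker finiteness statement might be true.

The closest earlier results that we know concern special situations. Paternain and Petean \cite{PP} showed that there are exactly four elliptic closed $5$-manifolds. For primes that are large compared with the dimension, Anick's models \cite{An} are available, and Powell \cite{Po} classified the models of $p$-elliptic rational spheres at such primes. DeVito and Kerin \cite{DK} showed that a simply connected even dimensional rational homology sphere has no torsion if it is a double disk bundle. In this paper we treat all dimensions and all primes.

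\begin{thmA}
For $n\ge2$ and $k\ge1$ there are constants $c(n)$ and $c(n,k)$ such that the following hold for every prime $p$ and every $p$-elliptic complex $X$ of dimension at most $n$.
\begin{enumerate}
\item If $\chi(X)\ne0$, then the $p$-primary torsion subgroup of $H_*(X)$ has order at most $c(n)$.
\item The $p$-primary torsion subgroup of $\pi_{2k}(X)$ has order at most $c(n,k)$.
\end{enumerate}
Moreover, the elliptic complexes of dimension at most $n$ realize only finitely many groups $\pi_{2k}(X)$, and those with $\chi(X)\ne0$ realize only finitely many graded groups $H_*(X)$.
\end{thmA}

Part (1) fails when $\chi(X)=0$, part (2) fails for odd homotopy groups, and both fail if $X$ is only rationally elliptic; see Example \ref{ex}. Our proof does not give values for the constants.

Theorem A comes from a limit theorem, which needs some notation. Fix primes $p_1,p_2,\dots$, not necessarily distinct, and a nonprincipal ultrafilter $\U$ on the set of indices. A sequence $G=(G_i)$ of finitely generated abelian groups is \emph{bounded} if $\dim G_i/p_iG_i$ is bounded. For such a sequence, let $\nu_N(G_i)$ be the number of summands $\Z/p_i^e$ with $p_i^e>N$ in a primary decomposition of $G_i$, and put
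\[
r(G)=\lim_{\U}\operatorname{rank}G_i,\qquad
\tau(G)=\lim_{N\to\infty}\lim_{\U}\nu_N(G_i).
\]
If the order of the $p_i$-primary torsion of $G_i$ tends to infinity, then $\tau(G)>0$, since the number of summands is bounded. A minimal Sullivan algebra $(\Lambda V,d)$ with $V=V^{\ge2}$ is called \emph{elliptic} if $V$ and $H^*(\Lambda V)$ are finite dimensional. The following is our main result.

\begin{thmB}
For each $i$, let $X_i$ be a $p_i$-elliptic complex of dimension at most $n$. Then the sequences $H_k=(H_k(X_i))$ and $\pi_k=(\pi_k(X_i))$ are bounded for each $k$. There is an elliptic minimal Sullivan algebra $(\Lambda V,d)$ over a field of characteristic zero such that, for all $k$,
\begin{align}
\dim H^k(\Lambda V)&=r(H_k)+\tau(H_k)+\tau(H_{k-1}),\label{hom}\\
\dim V^k&=r(\pi_k)+\tau(\pi_k)+\tau(\pi_{k-1}).\label{pi}
\end{align}
\end{thmB}

The ellipticity of the limit requires a polynomial bound on loop space homology which is uniform in both $X$ and $p$. We prove such a bound in Theorem \ref{growth}. As a further consequence we obtain a substitute for the finiteness that Totaro's examples rule out.

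\begin{thmC}
Fix $n$. The suspensions of the following spaces fall into finitely many homotopy types:
\begin{enumerate}
\item elliptic complexes of dimension at most $n$ with $\chi\ne0$;
\item connected closed smooth $n$-manifolds with $\chi\ne0$, finite fundamental group and elliptic universal cover.
\end{enumerate}
\end{thmC}

In particular, Bott's conjecture implies that closed nonnegatively curved $n$-manifolds with $\chi\ne0$ have finitely many stable homotopy types (Corollary \ref{bott}).

We deduce Theorem A from Theorem B at once, using three known facts. The first two concern an elliptic minimal Sullivan algebra over any field of characteristic zero \cite{Ha}, \cite{FH}, \cite[\S32]{FHT3}. The third is from \cite{FHT2}.
\begin{enumerate}
\item[(F1)] $\dim V^{\rm even}\le\dim V^{\rm odd}$. If $H^*(\Lambda V)$ has nonzero Euler characteristic, then $H^{\rm odd}(\Lambda V)=0$.
\item[(F2)] Let $m$ be the top degree of $H^*(\Lambda V)$. Then $V^j=0$ for $j>2m$, and $m=\sum_j\epsilon_j\dim V^j$, where $\epsilon_j=j$ for odd $j$ and $\epsilon_j=1-j$ for even $j$.
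\item[(F3)] If $X$ is $p$-elliptic, then $H^*(X;\F_p)$ satisfies Poincar\'e duality.
\end{enumerate}

\begin{proof}[Proof of Theorem A from Theorem B]
(1) If there is no bound, choose $p_i$ and $X_i$ with $\chi(X_i)\ne0$ such that the order of the $p_i$-primary torsion of $H_j(X_i)$ tends to infinity for some fixed $j$. Then $\tau(H_j)>0$, so $H^j(\Lambda V)$ and $H^{j+1}(\Lambda V)$ are both nonzero by \eqref{hom}. The terms involving $\tau$ cancel in the alternating sum of \eqref{hom}, so $H^*(\Lambda V)$ has Euler characteristic $\lim_\U\chi(X_i)\ne0$. This contradicts (F1).

(2) If there is no bound, choose $p_i$ and $X_i$ with $\tau(\pi_{2k})>0$. Let $m_i$ be the top degree of $H^*(X_i;\F_{p_i})$. By (F3) and simple connectivity, this cohomology vanishes in degrees $m_i\pm1$. Hence $m_i$ is also the top degree of $H^*(X_i;\Q)$. By \eqref{hom}, the top degree of $H^*(\Lambda V)$ is then $m=\lim_\U m_i$.

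The rational minimal model of $X_i$ is elliptic (see Lemma \ref{rat}). Applying (F2) to these models and passing to the limit gives $m=\sum_j\epsilon_jr(\pi_j)$; only $j\le2n$ contribute. Applying (F2) to $\Lambda V$, using \eqref{pi}, and subtracting, we get
\[
0=\sum_j(\epsilon_j+\epsilon_{j+1})\,\tau(\pi_j)=2\sum_{j\text{ even}}\tau(\pi_j),
\]
a contradiction.

Finally, the first assertion of Theorem B shows that the ranks of $H_j(X)$ and $\pi_j(X)$ are bounded in terms of $n$ and $j$. The bounds in (1) and (2) allow only finitely many primes to contribute torsion. The last statement follows.
\end{proof}

In \S2 we prove the uniform growth bound. In \S3 we construct the limit algebra, prove Theorems B and C, and give geometric corollaries and examples. Homology has integer coefficients unless others are shown. We normalize the Lusternik--Schnirelmann category so that a point has category $0$; thus $\cat X\le n/2$ for a simply connected $n$-dimensional complex.

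\section{The loop space Poincar\'e series and its uniform bound}

Fix a prime $p$. For $m\ge1$ put
\[
\Phi_m=\begin{cases}1+t^m,& m\text{ odd},\\
1+t^m+\dots+t^{(p-1)m},& m\text{ even}.\end{cases}
\]
Every series in $1+t\Z[[t]]$ is uniquely a product $\prod_m\Phi_m^{\ell_m}$ with $\ell_m\in\Z$. We call the $\ell_m$ its \emph{exponents}. For even $m$,
\begin{equation}\label{chain}
(1-t^m)^{-1}=\Phi_m\Phi_{pm}\Phi_{p^2m}\cdots.
\end{equation}
Let $\mathcal M$ be the set of series of the form
\begin{equation}\label{M}
\prod_{m\ge2\text{ even}}
\Bigl(\frac{\Phi_m\Phi_{m-1}}{\Phi_{pm-1}}\Bigr)^{a_m}
\Bigl(\frac{\Phi_m\Phi_{m+1}}{\Phi_{pm+1}}\Bigr)^{b_m},
\qquad a_m,b_m\in\Z_{\ge0}.
\end{equation}
For even $m$, the $m$th exponent of \eqref{M} is $a_m+b_m$. So in a sequence of elements of $\mathcal M$ tending $t$-adically to $1$, each $a_m$ and $b_m$ is eventually zero. Hence $\mathcal M$ is closed under convergent infinite products.

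Hopf algebras in this section are connected, associative, coassociative and of finite type over $\F_p$, and commutativity is meant in the graded sense. A differential has degree $+1$ or $-1$ and is compatible with all the structure maps. We write $P_\Gamma$ for the Poincar\'e series of $\Gamma$. The next lemma is a numerical form of Browder's analysis of differential Hopf algebras \cite{B2}, and we prove it by his method.

\begin{lemma}\label{browder}
Let $\Gamma$ be a commutative differential Hopf algebra. Then the exponents of $P_\Gamma$ are nonnegative, and $Q(\Gamma)=P_\Gamma/P_{H(\Gamma)}$ lies in $\mathcal M$.
\end{lemma}

\begin{proof}
The filtration by powers of the augmentation ideal $I$ is finite in each degree and is compatible with the product, the coproduct and the differential. The pages $E_r$ of its spectral sequence are therefore differential Hopf algebras, with
\[
P_{E_0}=P_\Gamma,\qquad Q(\Gamma)=\prod_{r\ge0}Q(E_r).
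\]
The algebra $E_0$ is generated by $I/I^2$, so it is primitively generated. Call a Hopf algebra \emph{truncated} if it is commutative and $x^p=0$ for all $x$ of positive degree. We proceed in three steps.

First suppose that $\Gamma$ is truncated and primitively generated. By \cite[Theorem 6.11]{MM}, it is the free commutative algebra on its space $L$ of primitives, modulo $p$th powers. So its exponents are the numbers $\dim L_m$. The differential preserves $L$. A basis of $L$ adapted to the differential splits $\Gamma$ as a tensor product of monogenic factors with zero differential and factors
\[
\F_p[x]/(x^p)\otimes\Lambda(y),\qquad |x|=m\text{ even},\quad |y|=m\pm1,
\]
with $dx=y$ or $dy=x$. In either case the homology of this factor is the exterior algebra on the class of $x^{p-1}y$, which is primitive of degree $pm\pm1$. Thus $Q(\Gamma)\in\mathcal M$, and $H(\Gamma)$ is again truncated and primitively generated.

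Next suppose that $\Gamma$ is truncated. Then $E_0$ is truncated and primitively generated. By induction the first step applies to every $E_r$, and the lemma holds for $\Gamma$.

In general, the dual of the primitively generated Hopf algebra $E_0$ is truncated \cite[Proposition 4.20]{MM}. Being truncated passes to homology, so the second step applies to the dual of every $E_r$. Dualizing changes neither $P$ nor $Q$, and the lemma follows.
\end{proof}

We also need a standard criterion in characteristic zero. For a minimal Sullivan algebra $\Lambda V$ over a field $K$, the graded vector space $\Tor_{\Lambda V}(K,K)$ is $\Lambda(sV)$, where $(sV)^k=V^{k+1}$.

\begin{lemma}\label{rat}
Let $(\Lambda V,d)$ be a minimal Sullivan algebra of finite type over a field of characteristic zero, with $V=V^{\ge2}$ and $\dim H^*(\Lambda V)<\infty$. If $\Lambda(sV)$ has polynomial growth, then $\Lambda V$ is elliptic. In particular, the rational minimal model of a $p$-elliptic complex is elliptic.
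\end{lemma}

\begin{proof}
The odd part of $V$ gives polynomial generators of $\Lambda(sV)$, so it is finite dimensional. For large $m$, the quotient $\Lambda V^{>m}$ of $\Lambda V$ is therefore a polynomial algebra with zero differential. The algebra $\Lambda V$ has finite category, and by the mapping theorem \cite[\S29]{FHT3} so does this quotient. Hence $V^{>m}=0$. For the last assertion, note that $\Lambda(sV)\cong H^*(\Omega X;\Q)$ and that rational Betti numbers do not exceed mod $p$ Betti numbers.
\end{proof}

Let $X$ be $p$-elliptic and put $A=H_*(\Omega X;\F_p)$. We use the depth theorem \cite{FHLT} and the structure theorem for elliptic Hopf algebras \cite{FHT1}.
\begin{enumerate}
\item[(F4)] $\Ext^j_A(\F_p,A)\ne0$ for some $j\le\cat X$.
\item[(F5)] $A$ is a finitely generated module over a central sub Hopf algebra $Z$ which is a polynomial algebra on finitely many generators.
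\end{enumerate}
Write $P_p$ and $P_0$ for the Poincar\'e series of $\Omega X$ over $\F_p$ and $\Q$.

\begin{theorem}\label{growth}
Let $X$ be $p$-elliptic.
\begin{enumerate}
\item The rational functions $P_p$ and $P_0$ have the same order at $t=-1$.
\item $P_p(t)\le(1-t)^{-3\cat X}$ for $0<t<1$. Consequently, for all $N\ge1$,
\[
\sum_{k\le N}\dim H_k(\Omega X;\F_p)\le3(N+1)^{3\cat X}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $z_1,\dots,z_\rho$ be the generators of $Z$, of degrees $w_1,\dots,w_\rho$. Replacing $Z$ by its subalgebra of squares when $p=2$, we may assume that all $w_j$ are even. By \cite[Theorem 4.4]{MM}, $A$ is free over $Z$. So the $z_j$ form a central regular sequence in $A$ which annihilates $\F_p$, and the usual induction with long exact sequences gives $\Ext^j_A(\F_p,A)=0$ for $j<\rho$. By (F4), $\rho\le\cat X$.

Freeness and Lemma \ref{rat} give
\begin{equation}\label{forms}
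P_p=\frac{f(t)}{\prod_{j=1}^{\rho}(1-t^{w_j})},\qquad
P_0=\frac{\prod_{j=1}^{\sigma_0}(1+t^{u_j})}{\prod_{j=1}^{\rho_0}(1-t^{v_j})}.
\end{equation}
Here the $u_j$ are odd, the $v_j$ are even, and $\sigma_0\le\rho_0$ by (F1). The polynomial $f$ is the Poincar\'e series of the cocommutative Hopf algebra $A/\!/Z$. By Lemma \ref{browder}, applied to the dual with zero differential, $f$ is a finite product of $\Phi_m$'s.

Let $\ell_m$ and $\ell^0_m$ be the exponents of $P_p$ and $P_0$. They are nonnegative by \eqref{chain}. The sum $\sigma=\sum_{j\text{ odd}}\ell_j$ is finite, and $\sum_{j\text{ odd}}\ell_j^0=\sigma_0$.

The pages of the mod $p$ cohomology Bockstein spectral sequence of $\Omega X$ are commutative differential Hopf algebras \cite{B1}. The first page has Poincar\'e series $P_p$, and the series of the later pages converge to $P_0$. By Lemma \ref{browder}, $P_p/P_0$ has the form \eqref{M}. Set $a_m=b_m=0$ unless $m$ is a positive even integer. Comparing exponents, we find
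\begin{align}
\ell_m-\ell_m^0&=a_m+b_m &&(m\text{ even}),\label{even}\\
\ell_j-\ell_j^0&=a_{j+1}+b_{j-1}-a_{(j+1)/p}-b_{(j-1)/p}&&(j\text{ odd}).\notag
\end{align}
For even $N\ge2$, summing the second line over odd $j<N$ gives
\begin{equation}\label{window}
D(N):=\sum_{j<N,\ j\text{ odd}}(\ell_j-\ell_j^0)
=\sum_{N/p<m\le N}a_m+\sum_{N/p\le m<N}b_m.
\end{equation}
In particular $0\le D(N)\le\sigma$.

Choose an even $N$ such that $N/p$ exceeds $\deg f$ and all $u_j,v_j,w_j$, and such that $N$ lies in none of the progressions $\{p^ev_j\}_{e\ge0}$ and $\{p^ew_j\}_{e\ge0}$. The definition of $D$ gives $D(N)=\sigma-\sigma_0$. For even $m\ge N/p$, the exponents $\ell_m$ and $\ell_m^0$ count the progressions of the $w_j$ and of the $v_j$ that contain $m$. So by \eqref{even}, $a_m=b_m=0$ for $m=N$ and $m=N/p$. Each progression meets $(N/p,N]$ exactly once, and the right side of \eqref{window} equals $\rho-\rho_0$. Hence
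\begin{equation}\label{euler}
\sigma-\sigma_0=\rho-\rho_0\ge0.
\end{equation}
At $t=-1$, the polynomial $\Phi_m$ has a simple zero for odd $m$ and does not vanish for even $m$. So the pole orders of the functions \eqref{forms} are $\rho-\sigma$ and $\rho_0-\sigma_0$, which agree by \eqref{euler}.

(2) From \eqref{euler} and $\sigma_0\le\rho_0$ we get $\sigma\le\rho$ and $\rho_0\le\rho$. For $e\ge0$, let $J_e$ be the set of even integers in $[2p^e,2p^{e+1})$. By \eqref{window} and \eqref{chain},
\[
\sum_{m\in J_e}a_m\le D(2p^{e+1}-2)\le\sigma,\qquad
\sum_{m\in J_e}b_m\le D(2p^{e+1})\le\sigma,\qquad
\sum_{m\in J_e}\ell_m^0\le\rho_0.
\]
Thus $\sum_{m\in J_e}\ell_m\le3\rho$ by \eqref{even}. For $0<t<1$ and $m\in J_e$ we have $1\le\Phi_m(t)\le\Phi_{2p^e}(t)$. Therefore
\[
P_p(t)\le(1+t)^{\sigma}\prod_{e\ge0}\Phi_{2p^e}(t)^{3\rho}
=\frac{(1+t)^\sigma}{(1-t^2)^{3\rho}}\le(1-t)^{-3\cat X}.
\]
The sum of the coefficients of $P_p$ up to degree $N$ is at most $t^{-N}P_p(t)$. Taking $t=N/(N+1)$ gives the last inequality.
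\end{proof}

\begin{corollary}\label{betti}
The mod $p$ Betti numbers of a $p$-elliptic complex of dimension at most $n$ are bounded in terms of $n$ alone.
\end{corollary}

\begin{proof}
The bar construction on $C_*(\Omega X;\F_p)$ computes $H_*(X;\F_p)$. Filtering it by length, we see that the Poincar\'e series of $X$ is bounded coefficientwise by $\sum_{s\ge0}t^s(P_p-1)^s$. Now apply Theorem \ref{growth}(2) in degrees at most $n$.
\end{proof}

\section{Limits of elliptic spaces and their consequences}

We return to the primes $p_i$ and the ultrafilter $\U$. Ultraproducts are a standard way to pass from growing primes to characteristic zero; for their use in homotopy theory, see \cite{BSS}. The version below also treats growing powers of a fixed prime.

Let $R_i=\Z_{(p_i)}$ and $R=\prod_iR_i$. The function $a\mapsto\lim_\U|a_i|_{p_i}$ on $R$ is multiplicative, ultrametric and at most $1$, so its zero set $\mathfrak q$ is a prime ideal. Let $K$ be the fraction field of $R/\mathfrak q$. It has characteristic zero, because $|m|_{p_i}\ge1/m$ for every positive integer $m$. If $q_i$ is a power of $p_i$, then the image of $(q_i)$ in $K$ is zero exactly when $\lim_\U q_i=\infty$.

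For a sequence $M=(M_i)$ of $R_i$-modules, put
\[
F(M)=K\otimes_R\prod_iM_i.
\]
This is unchanged if we keep only the indices in some member of $\U$. There is a natural associative and symmetric map $F(M)\otimes_KF(M')\to F(M\otimes M')$, where $M\otimes M'=(M_i\otimes_{R_i}M_i')$.

We apply $F$ degreewise to sequences $C=(C_i)$ of nonnegatively graded cochain complexes of torsion free $R_i$-modules. Such a sequence is \emph{bounded} if, for each $k$, the modules $H^k(C_i)$ are generated by a bounded number of elements. The numbers $r$ and $\tau$ are defined for these modules as in \S1.

\begin{lemma}\label{F}
\begin{enumerate}
\item $F$ takes sequences of quasi-isomorphisms to quasi-isomorphisms.
\item If $C$ is bounded, then $\dim H^k(FC)=r(H^kC)+\tau(H^kC)+\tau(H^{k+1}C)$.
\item If $C$ and $C'$ are bounded, then $C\otimes C'$ is bounded, and $FC\otimes FC'\to F(C\otimes C')$ is a quasi-isomorphism.
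\end{enumerate}
\end{lemma}

\begin{proof}
(1) Finitely generated ideals of $R$ are principal, so $\mathfrak q$ is a directed union of ideals $aR$. Thus $F(M)$ is a localization of $\varinjlim_{a\in\mathfrak q}\prod_iM_i/a_iM_i$. It follows that $F$ preserves short exact sequences of torsion free modules. The cone of a quasi-isomorphism is spliced from such sequences, so it stays acyclic.

(2) There is a quasi-isomorphism $D_i\to C_i$, where $D_i$ is a direct sum of the following complexes: a copy of $R_i$ in degree $k$ for each free summand of $H^k(C_i)$, and $R_i\xrightarrow{q}R_i$ in degrees $k-1,k$ for each cyclic summand of order $q$. In any finite range of degrees, the numbers of summands are constant on a member of $\U$. List the finite summands in each degree by increasing order. Each resulting sequence of two term complexes becomes $K\to K$ under $F$. This map is zero if the orders tend to infinity along $\U$, and it is invertible otherwise.

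(3) Tensor products of complexes of torsion free $R_i$-modules preserve quasi-isomorphisms. By (1), we may replace $C$ and $C'$ by the complexes $D$ and $D'$ just described. Their ranks are bounded in each degree, so $D\otimes D'$ is bounded and the map is an isomorphism.
\end{proof}

Let $Y=(Y_i)$ be a sequence of pointed connected spaces with finitely generated homology groups, regarded as simplicial sets. We call $Y$ \emph{bounded} if each sequence $H_kY=(H_k(Y_i))$ is bounded. Applying $F$ to the normalized cochains $C^*(Y_i;R_i)$ gives an augmented differential graded $K$-algebra $\mathcal C(Y)$. For bounded $Y$, Lemma \ref{F}(2) and the universal coefficient theorem give
\begin{equation}\label{dimH}
\dim H^k(\mathcal C(Y))=r(H_kY)+\tau(H_kY)+\tau(H_{k-1}Y)
\le\lim_\U\dim H_k(Y_i;\F_{p_i}).
\end{equation}

Reduced normalized cochains are naturally an algebra over the Barratt--Eccles operad $\mathcal E$ \cite{BF}. This $E_\infty$ operad is defined over $\Z$ and contains the associative operad, which acts by the cup product. The action is given by multilinear operations, so it passes through $F$. Over a field of characteristic zero, every $\mathcal E$-algebra is joined to a commutative differential graded algebra by a natural chain of quasi-isomorphisms of $\mathcal E$-algebras \cite[Part II]{KM}, \cite{Hi}.

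Applying this to the augmentation ideal and adjoining a unit, we obtain an augmented commutative algebra $\mathcal A(Y)$. It is naturally quasi-isomorphic to $\mathcal C(Y)$ through augmented associative algebras, all of which are $K$ when $Y$ is a point. We allow $\mathcal A(Y)$ to be $\Z$-graded. This does not affect the inductive construction of absolute or relative minimal models, which uses only cohomological hypotheses on the target. If $Y$ is bounded and the $Y_i$ are simply connected, then $\mathcal A(Y)$ has a minimal model $\Lambda V(Y)$, with $V(Y)$ of finite type and in degrees at least $2$.

\begin{lemma}\label{fib}
Let $G_i\to E_i\to B_i$ be fibrations of spaces as above, with $B_i$ simply connected and with $E$ and $B$ bounded.
\begin{enumerate}
\item $G$ is bounded, and the natural map $\Tor_{\mathcal A(B)}(K,\mathcal A(E))\to H^*(\mathcal A(G))$ is an isomorphism.
\item If $G_i$ and $E_i$ are also simply connected, then there is an exact sequence
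\[
\cdots\to V^k(B)\to V^k(E)\to V^k(G)\to V^{k+1}(B)\to\cdots.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may use Kan fibrations in which $B_i$ has one vertex and no nondegenerate edges. Then $\tilde C^*(B_i;R_i)$ lies in degrees at least $2$. In the bar complex
\[
T_i=\bigoplus_{s\ge0}\bigl(\tilde C^*(B_i;R_i)[1]\bigr)^{\otimes s}\otimes C^*(E_i;R_i),
\]
only the terms with $s\le k$ contribute in degree $k$. By the Eilenberg--Moore theorem \cite{EM}, restriction to the fiber gives a quasi-isomorphism $T_i\to C^*(G_i;R_i)$. By Lemma \ref{F}(3), the quotients of the length filtration of $T$ are bounded. Hence $T$ and $G$ are bounded.

The corresponding bar complex for $\mathcal C(B)$ and $\mathcal C(E)$ maps to $F(T)$. This map is a quasi-isomorphism on each length quotient by Lemma \ref{F}(3), so it is a quasi-isomorphism. So is $F(T)\to\mathcal C(G)$, by Lemma \ref{F}(1). This proves the assertion with $\mathcal C$ in place of $\mathcal A$. Bar complexes over a field preserve quasi-isomorphisms, so it holds for $\mathcal A$ too.

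(2) Put $U=V(B)$, and extend the map $\Lambda U\to\mathcal A(B)\to\mathcal A(E)$ to a minimal relative Sullivan model $\Lambda U\otimes\Lambda W\to\mathcal A(E)$. Since $U$ maps to zero in $\mathcal A(G)$, there is an induced map $\Lambda W\to\mathcal A(G)$. It is a quasi-isomorphism by (1), so $W\cong V(G)$. The linear part of the differential on $U\oplus W$ is a map $W\to U$, and its homology is $V(E)$ \cite[\S14]{FHT3}. This gives the exact sequence.
\end{proof}

\begin{proposition}\label{homotopy}
Let $Y$ be a bounded sequence of simply connected spaces. Then each sequence $\pi_kY=(\pi_k(Y_i))$ is bounded, and
\[
\dim V^k(Y)=r(\pi_kY)+\tau(\pi_kY)+\tau(\pi_{k-1}Y).
\]
\end{proposition}

\begin{proof}
First let $Y_i=K(\Z^{s_i},k)$, with $k\ge2$ and $s_i$ bounded. This sequence is bounded, and it equals a fixed space $Y_0$ on a member of $\U$. The diagonal map $K\otimes C^*(Y_0;\Z)\to\mathcal C(Y)$ is a quasi-isomorphism of algebras, as one sees by replacing the cochains of $Y_0$ by a free complex of finite type. Hence $H^*(\mathcal A(Y))$ is free commutative on its degree $k$ part, and $V(Y)=V^k(Y)=H^k(\mathcal A(Y))$.

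Next let $Y_i=K(G_i,k)$, with $k\ge2$ and $G$ a bounded sequence of groups. Torsion prime to $p_i$ does not affect $R_i$-cohomology, so we discard it. Choose a minimal diagonal presentation
\[
0\to\Z^{s_i}\to\Z^{s_i+r_i}\to G_i\to0.
\]
Then $Y_i$ is the fiber of $K(\Z^{s_i},k+1)\to K(\Z^{s_i+r_i},k+1)$, so $Y$ is bounded by Lemma \ref{fib}(1). Put $s=\lim_\U s_i$. The induced map on $V^{k+1}=H^{k+1}$ is a diagonal map $K^{s+r(G)}\to K^s$ of rank $s-\tau(G)$. By Lemma \ref{fib}(2), $V(Y)$ lies in degrees $k$ and $k+1$, with
\begin{equation}\label{KG}
\dim V^k(Y)=r(G)+\tau(G),\qquad \dim V^{k+1}(Y)=\tau(G).
\end{equation}

In general, let $Y\langle k\rangle$ be the sequence of $k$-connected covers, and consider the fibrations
\[
Y\langle k\rangle\to Y\langle k-1\rangle\to K(\pi_kY,k),\qquad k\ge2.
\]
If $Y\langle k-1\rangle$ is bounded, then so is $\pi_kY$, by the Hurewicz theorem. Then the base is bounded, and so is the fiber. By induction all these sequences are bounded.

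By \eqref{dimH}, $V(Y\langle k\rangle)$ lies in degrees at least $k+1$, while $V(K(\pi_kY,k))$ lies in degrees at most $k+1$. So the connecting maps in Lemma \ref{fib}(2) vanish, and
\[
V(Y\langle k-1\rangle)\cong V(K(\pi_kY,k))\oplus V(Y\langle k\rangle).
\]
Iterating this and using \eqref{KG} gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem B]
The sequence $X=(X_i)$ is bounded by Corollary \ref{betti}. Put $V=V(X)$. Formula \eqref{hom} is \eqref{dimH}, and it shows that $H^*(\Lambda V)$ is finite dimensional. Proposition \ref{homotopy} gives the boundedness of $\pi_k$ and formula \eqref{pi}.

Lemma \ref{fib}(1), applied to the path fibrations, gives
\[
\Lambda(sV)\cong\Tor_{\Lambda V}(K,K)\cong H^*(\mathcal C(\Omega X)).
\]
By \eqref{dimH} and Theorem \ref{growth}(2), the part of this space in degrees at most $N$ has dimension at most $3(N+1)^{3n/2}$. By Lemma \ref{rat}, $\Lambda V$ is elliptic.
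\end{proof}

To pass from homology groups to homotopy types we use a standard argument with homology decompositions.

\begin{proposition}\label{susp}
The suspensions of the connected finite complexes with given integral homology groups fall into finitely many homotopy types.
\end{proposition}

\begin{proof}
Let $S$ be such a suspension, and take a homology decomposition $S_2\subset S_3\subset\cdots$ of $S$ \cite[Theorem 4H.3]{Hat}. Here $S_2$ is the Moore space $M(H_2S,2)$, and $S_k$ is the mapping cone of a map $h_k\colon M(H_kS,k-1)\to S_{k-1}$. The process stops at the top degree of $H_*(S)$. It suffices to show that, given $S_{k-1}$, there are finitely many choices for $h_k$.

The rational Hurewicz map of a suspension is onto, and $S_k\to S$ is $k$-connected. So $\pi_k(S_k)$ maps rationally onto
\[
H_k(S_k)\cong H_k(S_k,S_{k-1})\cong\pi_k(S_k,S_{k-1}).
\]
Thus the boundary map $\pi_k(S_k,S_{k-1})\to\pi_{k-1}(S_{k-1})$ has finite image.

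The domain of $h_k$ is a wedge of $(k-1)$-spheres and a Moore space $M(T,k-1)$ with $T$ finite. On each sphere, $h_k$ lies in the image of the boundary map, hence in the finite torsion subgroup of $\pi_{k-1}(S_{k-1})$. The group $[M(T,k-1),S_{k-1}]$ is an extension of $\Hom(T,\pi_{k-1}S_{k-1})$ by $\Ext(T,\pi_kS_{k-1})$, so it is finite as well.
\end{proof}

\begin{proof}[Proof of Theorem C]
Part (1) follows from Theorem A and Proposition \ref{susp}. For (2), let $M$ have fundamental group $\pi$ and universal cover $\tilde M$. Since $\chi(\tilde M)=|\pi|\chi(M)\ne0$, Theorem A leaves finitely many possibilities for $H_*(\tilde M)$, and $|\pi|$ is bounded. The spectral sequence $H_s(\pi;H_t(\tilde M))\Rightarrow H_{s+t}(M)$, computed with the bar resolution, bounds the number of generators of $H_*(M)$. By the transfer, the torsion of $H_*(M)$ is killed by $|\pi|$ times the order of the torsion of $H_*(\tilde M)$. So there are finitely many possibilities for $H_*(M)$, and Proposition \ref{susp} applies.
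\end{proof}

We give two geometric consequences. The first is unconditional.

\begin{corollary}
Consider the simply connected closed Riemannian $n$-manifolds having a pair of nonconjugate points between which the number of geodesics of length at most $L$ grows at most polynomially in $L$. For each $k$ they realize finitely many groups $\pi_{2k}$, and those with $\chi\ne0$ have finitely many stable homotopy types.
\end{corollary}

\begin{proof}
By Gromov \cite{G1}, such a manifold $M$ has a constant $C$ for which $\sum_{j\le N}\dim H_j(\Omega M;\F_p)$ is at most the number of these geodesics of length at most $CN$, for all $p$ and $N\ge1$. So $M$ is elliptic, and Theorems A and C apply.
\end{proof}

\begin{corollary}\label{bott}
Assume the integral form of Bott's conjecture in dimensions at most $n$. Then the connected closed $n$-manifolds of nonnegative sectional curvature realize finitely many groups $\pi_{2k}$ for each $k$, and those with $\chi\ne0$ have finitely many stable homotopy types.
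\end{corollary}

\begin{proof}
By Cheeger and Gromoll \cite{CG}, the universal cover is the product of a Euclidean space and a closed nonnegatively curved manifold, and the fundamental group is finite if $\chi\ne0$. Apply Theorems A and C.
\end{proof}

Hopf's conjecture predicts $\chi>0$ for positively curved closed manifolds of even dimension. Together with Bott's conjecture, it would therefore give finitely many stable homotopy types of such manifolds in each even dimension.

Under two sided curvature bounds and a diameter bound, every homotopy group of a simply connected closed $n$-manifold takes finitely many values \cite{Tu}. The first example below shows that this fails in odd degrees if one assumes only nonnegative curvature.

\begin{example}\label{ex}
(1) A linear $S^3$-bundle over $S^4$ with Euler number $m\ge1$ is elliptic, by the Serre spectral sequence of the looped fibration. It carries nonnegative curvature \cite{GZ}, and it has $\chi=0$ and $H_3=\pi_3=\Z/m$. So Theorem A(1) needs $\chi\ne0$, and Theorem A(2) does not extend to odd degrees.

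(2) The boundary of a regular neighborhood of the Moore space $M(\Z/m,2)$ in $\mathbb R^7$ is a simply connected rational homology $6$-sphere with $H_2=\pi_2=\Z/m$. Its total Betti number is at most $6$ over every field. So rational ellipticity does not suffice for either part of Theorem A, even with bounded Betti numbers.

(3) The elliptic manifold $G_2/SO(4)$ has $\chi=3$ and $H_2=\pi_2=\Z/2$. So the torsion bounded in Theorem A need not vanish.

(4) Totaro's biquotients $(S^3)^3/T^3$ \cite{To} are elliptic, have $\chi=8$, and realize infinitely many rational cohomology rings. So the suspension in Theorem C cannot be omitted.
\end{example}

\end{document}
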